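\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\R}{\mathbb R}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dv}{\operatorname{div}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{pro}[theorem]{Proposition}

\begin{document}

\begin{center}
{\bf Global Regularity for Solutions to the Navier-Stokes Equations\\
with One Vanishing or Small Component of the Vorticity}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace{0.5cm}
\noindent{\bf Abstract }
A strong solution to the three-dimensional Navier-Stokes equations in the whole space cannot blow up if one Cartesian component of its vorticity vanishes, or keeps a sign. No symmetry and no scale-invariant (Type I) bound is assumed. The reason is a new a priori estimate which has the scaling of the equations. As consequences, we obtain a regularity criterion for all finite energy suitable weak solutions in terms of a single component of the vorticity, and a global existence theorem for large data.

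\vspace{0.5cm}
\noindent{\bf Mathematics subject classification}: 35Q30, 76D03, 35B65.

\section{Introduction and Main Result}

This paper is concerned with the three-dimensional Navier-Stokes equations (NSE's) without external force,
\begin{equation}\label{11}
\pa_tv+v\cdot\na v-\Delta v=-\na p,\qquad \dv v=0,
\end{equation}
and with the following question. Can smoothness of $v$ be deduced from information on one component $\omega_3=\pa_1v_2-\pa_2v_1$ of the vorticity $\omega=\curl v$, when nothing beyond finite energy is known about the rest of the flow?

For $z_0=(x_0,t_0)$, we write $Q(z_0,r)=B(x_0,r)\times]t_0-r^2,t_0[$. The center is omitted if it is the origin, and the radius is omitted if it equals one. A point $z_0$ is called regular if $v$ is bounded in some $Q(z_0,r)$, and singular otherwise. We work with the class of solutions from \cite{CKN} and \cite{Li}.

\begin{definition}
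A pair $v\in L_\infty(-1,0;L_2(B))\cap L_2(-1,0;W^1_2(B))$, $p\in L_{3/2}(Q)$ is a suitable weak solution in $Q$ if (\ref{11}) and the local energy inequality
$$\pa_t|v|^2-\Delta|v|^2+2|\na v|^2+\dv\big((|v|^2+2p)v\big)\le0$$
hold in $Q$ in the sense of distributions.
\end{definition}

The same definition is used in other cylinders. The functionals
$$A(z_0,r)=\operatorname*{ess\,sup}_{t_0-r^2<t<t_0}\frac1r\int\limits_{B(x_0,r)}|v|^2dx,\qquad
E(z_0,r)=\frac1r\int\limits_{Q(z_0,r)}|\na v|^2dz,$$
$$C(z_0,r)=\frac1{r^2}\int\limits_{Q(z_0,r)}|v|^3dz,\qquad
D_0(z_0,r)=\frac1{r^2}\int\limits_{Q(z_0,r)}|p-[p]_{B(x_0,r)}|^{\frac32}dz,$$
where $[p]$ is the spatial mean value, are invariant under the scaling $v\mapsto\lambda v(\lambda x,\lambda^2t)$, $p\mapsto\lambda^2p(\lambda x,\lambda^2t)$. Their boundedness as $r\to0$ is called a critical Morrey, or Type I, condition. It is not known to hold for finite energy solutions, and it is not known to imply regularity. G.~Seregin showed that it does imply regularity in combination with various weak smallness assumptions. One of his results is

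\begin{theorem}[\cite{S}]\label{t12}
For every $M>0$ there is $\varepsilon(M)>0$ such that $z=0$ is a regular point of a suitable weak solution in $Q$ whenever
$$\limsup_{r\to0}E(r)<M,\qquad\liminf_{r\to0}\frac1r\int\limits_{Q(r)}|\pa_3v|^2dz<\varepsilon(M).$$
\end{theorem}

Behind a statement of this kind there is a class of degenerate flows known to be smooth. In Theorem \ref{t12}, these are the flows independent of $x_3$. Flows with $v_3=0$ are smooth by \cite{NP1}, which leads to the criterion of \cite{KRZ}. Flows with $\omega_1=\omega_2=0$ are the model for the criterion of \cite{CC} in terms of two components of the vorticity.

Whether one component of the vorticity can control regularity is an old question, stated as open in \cite{NP2}. Here, regularity of the degenerate flows, those with $\omega_3=0$, is itself the problem. Lei, Ren, and Tian \cite{LRT} proved regularity under the opposite assumption $|\omega|\le c(1+|\omega_3|)$, and asked what happens if $\omega_3\ge0$, see \cite[Remark 1.3]{LRT}. Plane flows and axially symmetric flows without swirl, see \cite{La} and \cite{UY}, are the classical smooth examples. The maximum principles used for them come from the symmetry. In general, $\omega_3=0$ says only that the vortex lines are horizontal curves, and it does not remove vortex stretching.

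Our main result is

\begin{theorem}\label{t13}
Let $v$ and $p$ be a suitable weak solution in $Q$, with $v$ real analytic in $(x,t)$ in the open cylinder $Q$. If $\omega_3=0$ in $Q$, then $z=0$ is a regular point of $v$.
\end{theorem}

Analyticity is a qualitative assumption and puts no restriction on the growth of $v$ as $t\to0$. For the Cauchy problem and the periodic problem, it holds automatically up to the first singular time, see Lemma \ref{l51}.

For a divergence free $v_0\in W^1_2(\R^3)$, let $T_*$ be the maximal time of existence of the strong solution with initial data $v_0$. Every weak Leray-Hopf solution with the same data coincides with it on $]0,T_*[$. The next statement answers the question from \cite{LRT} for this Cauchy problem.

\begin{cor}\label{c14}
Suppose that the strong solution satisfies either $\omega_3=0$ in a non-empty open subset of $\R^3\times]0,T_*[$, or $\omega_3\ge0$ in $\R^3\times I$ for a non-empty open interval $I\subset]0,T_*[$. Then $T_*=+\infty$.
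\end{cor}

Vanishing can be relaxed to smallness. We put $\omega_3^-=\max\{-\omega_3,0\}$. In contrast to Theorem \ref{t12}, the number $M$ below bounds only the energy.

\begin{theorem}\label{t15}
For every $M>0$ and $\tau\in]0,1]$ there is $\varepsilon=\varepsilon(M,\tau)>0$ with the following property. Let $v$ and $p\in L_{3/2}(\R^3\times]-1,0[)$ be a suitable weak solution in $\R^3\times]-1,0[$ with
\begin{equation}\label{12}
\operatorname*{ess\,sup}_{-1<t<0}\int\limits_{\R^3}|v|^2dx+\int\limits_{-1}^0\int\limits_{\R^3}|\na v|^2dz\le M.
\end{equation}
If
\begin{equation}\label{13}
\int\limits_{-1}^{-1+\tau}\int\limits_B|\omega_3|^2dz<\varepsilon\qquad\mbox{or}\qquad
\int\limits_{-1}^{-1+\tau}\int\limits_{\R^3}|\omega_3^-|^2dz<\varepsilon,
\end{equation}
then $z=0$ is a regular point of $v$.
\end{theorem}

By \cite{Le}, there is a universal $\tau_0>0$ such that $T_*>\tau_0\ell^2$, where $\ell=\|\na v_0\|_{L_2}^{-2}$. It turns out to be enough to observe $\omega_3$ on this short interval.

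\begin{cor}\label{c16}
For every $M>0$ there is $\widehat\varepsilon(M)>0$ such that $T_*=+\infty$ whenever
$$\|v_0\|_{L_2}\|\na v_0\|_{L_2}\le M,\qquad
\frac1\ell\int\limits_0^{\tau_0\ell^2}\int\limits_{\R^3}|\omega_3^-|^2dz<\widehat\varepsilon(M).$$
\end{cor}

Let us describe the proof of Theorem \ref{t13}. If $\omega_3=0$, then $v_3$ is constant along vortex lines. Analyticity allows us to group the vortex lines in each horizontal plane into classes which move with a common vertical speed and are parametrized by an interval. The length $m(x_3,t)$ of this interval, measured by the flux of vorticity, satisfies
$$\pa_tm+\pa_3\Phi-\pa_3^2m=-\mu+\mbox{boundary terms},\qquad\mu\ge0.$$
The integral $\int m\,dx_3$ and the mass of $\mu$ are scale-invariant, and both are bounded a priori. The first bound places $v$ in the critical Morrey spaces. The second excludes a singularity, since a singularity would produce a fixed amount of $\mu$ at arbitrarily small scales.

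Several earlier ideas enter. For axially symmetric flows without swirl, the monotonicity of the flux $\int|\omega_\theta|\,dr\,dx_3$ is proved in \cite{GS}. The integrated oscillation of a flux function appears in the study of toroidal magnetic fields in \cite{KSB} and \cite{Ka}. The strategy of passing from a flux bound to a Type I bound and then to regularity is that of \cite{LRT}; the flux used there is $\int|\omega_3|\,dx_1dx_2$, which vanishes in our case. Our derivation of the Morrey bounds follows \cite{SZ}, and the compactness step in Theorem \ref{t15} is of the kind used in \cite{S} and \cite{KRZ}.

We should also say what is not proved. The numbers $\varepsilon$ and $\widehat\varepsilon$ are not explicit and depend on $M$, so we do not obtain a criterion of Serrin type for $\omega_3$. We do not know whether analyticity in time can be dropped from Theorem \ref{t13}. Finally, we do not classify the flows with $\omega_3=0$. Locally they need not be symmetric, as $v=f(x_1,x_2,t)e_3$ with a caloric $f$ shows, but we do not know whether non-symmetric ones of finite energy exist in $\R^3$.

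\section{Estimates of Suitable Weak Solutions}

Here we collect the known facts to be used. Universal constants are denoted by $c$. For $0<r\le\varrho$ and any center, we have, see \cite[Section 2]{S},
\begin{equation}\label{21}
A(r/2)+E(r/2)\le c\big[1+C(r)+D_0(r)\big],
\end{equation}
\begin{equation}\label{22}
D_0(r)\le c\Big[\Big(\frac r\varrho\Big)^{\frac52}D_0(\varrho)+\Big(\frac\varrho r\Big)^2C(\varrho)\Big].
\end{equation}

\begin{lemma}\label{l21}
Consider suitable weak solutions in $Q$ with $C(1)+D_0(1)\le M$.

a) The set of $x\in B$ for which $(x,0)$ is singular is relatively closed and has zero one-dimensional Hausdorff measure.

b) If $|v|\le1$ in $Q$, then each $\na^jv$, $j\ge0$, is H\"older continuous in $\overline Q(1/2)$, with a norm bounded in terms of $j$ and $M$.

c) There is $a\in]2/3,3/4[$ such that $|v|\le c(M)$ for $|x|=a$, $-1/4<t\le0$.

d) Any sequence of such solutions, with $[p]_B=0$, has a subsequence converging to a suitable weak solution in each $Q(r)$, $r<1$. The velocities converge strongly in $L_3$ and the pressures weakly in $L_{3/2}$. If $z=0$ is singular for all terms of the sequence, then it is singular for the limit.
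\end{lemma}

For a), see \cite{CKN} and \cite{LS}. Statement b) follows from (\ref{22}) and \cite[Lemma 2.2]{ESS}. Statement c) is due to \cite{LR}; in this form it is contained in \cite[Lemma 2.4]{LRT}. Statement d) is due to \cite{Li} and \cite{RS}; see \cite[Lemma 2.2 and Proposition 2.3]{AB}.

\section{A Priori Estimate of the Flux}

In this section, $v$ satisfies the assumptions of Theorem \ref{t13}. We write
$$y=(x_1,x_2),\quad\zeta=(x_3,t),\quad v'=(v_1,v_2),\quad w=v_3,\quad|x|_*=\max\{|y|,|x_3|\}.$$
Operators with a prime act in $y$.

By Lemma \ref{l21} a), the values of the Lipschitz function $|x|_*$ at the singular points $(x,0)$ with $|x|_*\le1/2$ form a compact set of measure zero. Using also b), we fix numbers $0<\rho-\delta<\rho+\delta<1/2$ such that
\begin{equation}\label{31}
v,\ \na v,\ \na^2v\quad\mbox{are bounded in}\quad\{\rho-\delta\le|x|_*\le\rho+\delta\}\times[-1/4,0[.
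\end{equation}
Let
$$\Omega=\{|y|\le\rho\},\qquad\widetilde\Omega=\{|y|<\rho+\delta\},\qquad\Pi=]-\rho-\delta,\rho+\delta[\times]-1,0[.$$

Since $\omega_3=0$ and $\dv\omega=0$, there is an analytic function $g$ in $\widetilde\Omega\times\Pi$ with
$$\omega=\curl(ge_3)=(\pa_2g,-\pa_1g,0),\qquad g(0,\zeta)=0.$$
The third component of the vorticity equation reduces to $\omega\cdot\na w=0$, that is,
\begin{equation}\label{32}
\pa_1g\,\pa_2w-\pa_2g\,\pa_1w=0.
\end{equation}
Hence $w\na'g=\na'F$ for an analytic function $F$. With $q=p+|v|^2/2$, the NSE's become
$$\pa_tv'-w\na'g+\na'q=\Delta v',\qquad\pa_tw+v'\cdot\na'g+\pa_3q=\Delta w.$$
We apply $\na'$ to the second equation, subtract $\pa_3$ of the first, and use the identity $\na'g=\na'w-\pa_3v'$. This gives
\begin{equation}\label{33}
\pa_tg+v'\cdot\na'g+\pa_3F-\Delta g=f(\zeta)
\end{equation}
with a function $f$ independent of $y$.

By (\ref{32}), $w$ is locally a function of $g$ wherever $\na'g\ne0$. Globally this may fail, and it is necessary to unfold $g$. This is done in the following lemma, proved in the Appendix.

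\begin{lemma}\label{l31}
Let $g$ and $w$ be real analytic in $\widetilde\Omega\times\Pi$ and satisfy (\ref{32}). To each $\zeta$ for which $g(\cdot,\zeta)$ is not constant, one can assign a function $h(\cdot,\zeta)\in C^1(\widetilde\Omega)$, defined up to its sign and an additive constant, so that:

a) at every point, $\na'h=\na'g$ or $\na'h=-\na'g$;

b) $g(\cdot,\zeta)$ and $w(\cdot,\zeta)$ are constant on each level set of $h(\cdot,\zeta)$, connected or not;

c) if $\na'g(y_*,\zeta)\ne0$ for all $\zeta$ in an open set $\Pi_*\subset\Pi$, and $h$ is normalized by $h=0$ and $\na'h=\na'g$ at $y_*$, then $h$ is continuous in $\widetilde\Omega\times\Pi_*$.
\end{lemma}

For a fixed $\zeta$, we may thus write $g=\widehat g(h)$ and $w=\widehat w(h)$. If $h(y)<h(\bar y)$, the derivative of $g$ along the segment $[y,\bar y]$ is analytic and not identically zero, so it has finitely many zeros. Between them, $dh=\pm dg$ with a constant sign. It follows that $\widehat w$ is continuous, that $\widehat g$ is continuous and piecewise linear with slopes $\pm1$, and that
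\begin{equation}\label{34}
F(\bar y)-F(y)=\int\limits_{h(y)}^{h(\bar y)}\widehat w\,\frac{d\widehat g}{d\lambda}\,d\lambda.
\end{equation}
The number of corners of $\widehat g$ in $]h(y),h(\bar y)[$ does not exceed the number of these zeros. It is bounded uniformly for $y,\bar y\in\Omega$ and $\zeta$ in a compact subset of $\Pi$. Indeed, the fibers of a compact semianalytic set under a projection have a bounded number of connected components, see \cite[Theorem 3.14]{BM}.

Let $h_+(\zeta)$ and $h_-(\zeta)$ be the maximum and the minimum of $h(\cdot,\zeta)$ over $\Omega$. We define
$$m=h_+-h_-,\qquad\Phi=\int\limits_{h_-}^{h_+}\widehat w\,d\lambda,\qquad b=\max_{y\in\pa\Omega}|\Delta'g-v'\cdot\na'g|,$$
and put $m=\Phi=0$ if $g(\cdot,\zeta)$ is constant. These functions of $\zeta$ do not depend on the normalization of $h$, and
\begin{equation}\label{35}
\max_\Omega|g|\le m\le2\rho\max_\Omega|\omega|,\qquad|\Phi|\le m\max_\Omega|w|.
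\end{equation}
By Lemma \ref{l31} c) and (\ref{35}), $m$ is continuous in $\Pi$.

\begin{pro}\label{p32}
a) The functions $m$ and $\Phi$ are locally Lipschitz in $\Pi$, and there is a non-negative Radon measure $\mu$ in $\Pi$ such that
\begin{equation}\label{36}
\pa_tm+\pa_3\Phi-\pa_3^2m=2b-\mu.
\end{equation}

b) Let $h$ be the function of Lemma \ref{l31} c), or its negative, and let
$$\psi=h_+-h,\qquad\Xi=\int\limits_h^{h_+}\widehat w\,d\lambda.$$
Then, in the interior of $\Omega\times\Pi_*$, these functions are locally Lipschitz, $|\Xi|\le\psi\max_\Omega|w|$, and
\begin{equation}\label{37}
\pa_t\psi+v'\cdot\na'\psi+\pa_3\Xi-\Delta\psi\ge-\,dy\otimes\mu
\end{equation}
in the sense of distributions.
\end{pro}

\textsc{Proof} The idea is to touch $m$ from below by a linear combination of values of $g$. Fix $\zeta_0$ with $m(\zeta_0)>0$, and take $h$ continuous for $\zeta$ near $\zeta_0$. At $\zeta_0$, let
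$$h_-=\lambda_0<\lambda_1<\dots<\lambda_n=h_+,$$
where $\lambda_1,\dots,\lambda_{n-1}$ are all the corners of $\widehat g$ between $h_-$ and $h_+$. Let $s_i$ be the slope of $\widehat g$ on $]\lambda_{i-1},\lambda_i[$. Choose $y_i\in\Omega$ with $h(y_i,\zeta_0)=\lambda_i$, taking $y_1,\dots,y_{n-1}$ on the open segment $]y_0,y_n[$. Only $y_0$ and $y_n$ can then lie on $\pa\Omega$. Keeping $y_i$ and $s_i$ fixed, we put
$$P(\zeta)=\sum_{i=1}^ns_i\big(g(y_i,\zeta)-g(y_{i-1},\zeta)\big)=\sum_{i=0}^na_ig(y_i,\zeta),\qquad R(\zeta)=\sum_{i=0}^na_iF(y_i,\zeta).$$
Here $a_0=-s_1$, $a_n=s_n$, $a_i=2s_i$ for the other $i$, and $\sum a_i=0$.

For $\zeta$ near $\zeta_0$, the numbers $h(y_i,\zeta)$ keep their order. Let $s(\lambda)$ be equal to $s_i$ on $]h(y_{i-1},\zeta),h(y_i,\zeta)[$ and to zero outside these intervals. By (\ref{34}),
$$m-P=\int\limits_{h_-}^{h_+}\Big(1-s\frac{d\widehat g}{d\lambda}\Big)d\lambda,\qquad
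\Phi-R=\int\limits_{h_-}^{h_+}\widehat w\Big(1-s\frac{d\widehat g}{d\lambda}\Big)d\lambda.$$
The expression in brackets is non-negative and vanishes for $\zeta=\zeta_0$. Therefore, near $\zeta_0$,
\begin{equation}\label{38}
m\ge P,\qquad m(\zeta_0)=P(\zeta_0),\qquad|\Phi-R|\le(m-P)\max_\Omega|w|.
\end{equation}
If $y_i$ is an interior point of $\Omega$, then $a_ig(\cdot,\zeta_0)$ has a local maximum there, so that $\na'g=0$ and $a_i\Delta'g\le0$ at this point. From (\ref{33}) and $\sum a_i=0$, we obtain, at $\zeta_0$,
\begin{equation}\label{39}
\pa_tP+\pa_3R-\pa_3^2P=\sum_{i=0}^na_i(\Delta'g-v'\cdot\na'g)(y_i,\zeta_0)\le2b.
\end{equation}
If $m(\zeta_0)=0$, then (\ref{38}) and the inequality in (\ref{39}) hold with $P=R=0$.

Since $n$ is bounded locally uniformly in $\zeta_0$, so are the $C^2$-norms of $P$ and $R$. Thus, locally, after adding a fixed multiple of $|\zeta|^2$, the continuous function $m$ has a local supporting affine function at every point, and hence is convex. In other words, $m$ is locally semiconvex. In particular, it is locally Lipschitz. By (\ref{38}), the pointwise Lipschitz constants of $\Phi$ are locally bounded, so $\Phi$ is locally Lipschitz too.

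By Alexandrov's theorem, $m$ has a second order Taylor expansion at almost every $\zeta_0$. At such a point, (\ref{38}) gives
$$\pa_tm=\pa_tP,\qquad\pa_3\Phi=\pa_3R,\qquad\pa_3^2m\ge\pa_3^2P.$$
The singular part of the measure $\pa_3^2m$ is non-negative by semiconvexity. Hence (\ref{39}) implies $\pa_tm+\pa_3\Phi-\pa_3^2m\le2b$ in the sense of distributions, which is a).

To prove b), we repeat the construction for the pair
$$\psi_-=h-h_-,\qquad\Xi_-=\int\limits_{h_-}^h\widehat w\,d\lambda$$
at an interior point $(\bar y,\zeta_0)$. If $\psi_-(\bar y,\zeta_0)=0$, we take $P=R=0$. Otherwise, we take $\lambda_n=h(\bar y,\zeta_0)$ and $y_n=\bar y$, and then replace $y_n$ in $P$ and $R$ by the variable $y$. Relations (\ref{38}) hold for $\psi_-$ and $\Xi_-$ near $(\bar y,\zeta_0)$. By (\ref{33}), at this point,
$$\pa_tP+v'\cdot\na'P+\pa_3R-\Delta P=\sum_{i=0}^{n-1}a_i(\Delta'g-v'\cdot\na'g)(y_i,\zeta_0)\le b.$$
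The same semiconvexity argument, now in the variables $(y,\zeta)$, yields
$$\pa_t\psi_-+v'\cdot\na'\psi_-+\pa_3\Xi_--\Delta\psi_-\le b.$$
Since $\psi=m-\psi_-$, $\Xi=\Phi-\Xi_-$, and $b\ge0$, subtraction from (\ref{36}) gives (\ref{37}). The bound for $\Xi$ is immediate from its definition. Proposition \ref{p32} is proved.

\begin{pro}\label{p33}
There are finite numbers $K$ and $M$ such that
\begin{equation}\label{310}
\sup_{-1/4<t<0}\int\limits_{-\rho}^\rho m(x_3,t)\,dx_3+\mu\big(]-\rho,\rho[\times]-1/4,0[\big)\le K
\end{equation}
and
\begin{equation}\label{311}
(A+C+D_0)(z_0,r)\le M\qquad\mbox{for}\quad|x_0|_*\le\rho,\quad-\tfrac18\le t_0\le0,\quad0<r\le\tfrac\delta8.
\end{equation}
\end{pro}

\textsc{Proof} Let $\eta(x_3)\ge0$ be smooth, equal to one for $|x_3|\le\rho$, and supported in $|x_3|<\rho+\delta$. We multiply (\ref{36}) by $\eta$ and integrate over the times between $-1/4$ and $t$:
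$$\int\eta m(x_3,t)dx_3+\iint\eta\,d\mu=\int\eta m(x_3,-\tfrac14)dx_3+\iint(2b\eta+\Phi\pa_3\eta+m\pa_3^2\eta)d\zeta.$$
By (\ref{31}) and (\ref{35}), the last integrand is bounded. This proves (\ref{310}).

Next, let the subscript $\epsilon$ denote convolution in $x$ with $\phi^\epsilon=\epsilon^{-3}\phi(\cdot/\epsilon)$, where $\phi\in C_0^\infty(B)$ is radial, non-negative, and has unit integral. We claim that, for some $K_1$,
\begin{equation}\label{312}
|v_\epsilon(x,t)|\le K_1/\epsilon\qquad\mbox{for}\quad|x|_*\le\rho+\tfrac\delta2,\quad-\tfrac14<t<0,\quad0<\epsilon\le\tfrac\delta4.
\end{equation}
For $|x|_*\ge\rho-\delta/2$, this follows from (\ref{31}). For the other $x$, put $U=\mathbb P(1_{\{|x|_*<\rho\}}\,ge_3)$, where $\mathbb P$ is the Leray projector. The kernel $\mathbb P(\phi^\epsilon e_3)$ is bounded by $c(|x|+\epsilon)^{-3}$, and the integral of this bound over any horizontal plane is at most $c/\epsilon$. So, by (\ref{35}) and (\ref{310}),
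$$|U_\epsilon|\le\frac c\epsilon\int\limits_{-\rho}^\rho\max_\Omega|g|\,dx_3\le\frac{cK}\epsilon.$$
In $\{|x|_*<\rho\}$, the field $v-U$ has zero curl and divergence and is therefore harmonic. The mean value property gives $v_\epsilon=U_\epsilon+v_{\delta/4}-U_{\delta/4}$ for $|x|_*\le\rho-\delta/2$. Since $v_{\delta/4}$ is bounded in terms of the energy and $\delta$, (\ref{312}) follows.

Let $z_0$ be as in (\ref{311}), $r\le\delta/4$, and $\lambda\ge2K_1/r$. We take $\epsilon=2K_1/\lambda$. At points of $B(x_0,r)$ where $|v|>\lambda$, we have $|v-v_\epsilon|>\lambda/2$. Also, $\|v-v_\epsilon\|_{L_2(B(x_0,r))}\le\epsilon\|\na v\|_{L_2(B(x_0,2r))}$. Hence
$$\big|\{x\in B(x_0,r):|v(x,t)|>\lambda\}\big|\le16K_1^2\lambda^{-4}\int\limits_{B(x_0,2r)}|\na v|^2dx.$$
We multiply by $3\lambda^2$ and integrate over $\lambda>\Lambda/r$, where $\Lambda\ge2K_1$, and then in time. Omitting $z_0$ from the notation, we find
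$$C(r)\le c\Lambda^3+cK_1^2\Lambda^{-1}E(2r).$$
For $X=C+D_0$ and $0<\theta\le1/4$, this estimate, (\ref{22}), and (\ref{21}) give
\begin{align*}
X(\theta r)&\le c\theta^{\frac52}D_0(r)+c\theta^{-2}C(r/4)\\
&\le c\big(\theta^{\frac52}+\theta^{-2}K_1^2\Lambda^{-1}\big)X(r)+c\theta^{-2}\big(\Lambda^3+K_1^2\Lambda^{-1}\big).
\end{align*}
We choose $\theta$ and then $\Lambda$ so that the coefficient of $X(r)$ is at most $1/2$. As $X(z_0,\delta/4)$ is bounded uniformly in $z_0$, iteration and (\ref{21}) yield (\ref{311}). Proposition \ref{p33} is proved.

\section{Proof of Theorems \ref{t13} and \ref{t15}}

The decisive step is

\begin{pro}\label{p41}
In the setting of Section 3, suppose that $z=0$ is a singular point. Then there is $c_*>0$ such that
$$\mu\big(]-\rho,\rho[\times]t,0[\big)\ge c_*\qquad\mbox{for all}\quad t\in]-1/4,0[.$$
\end{pro}

\textsc{Proof} \emph{Step 1: scaling.} Let $N_k=|v(x_k,t_k)|$ be the maximum of $|v|$ over $\{|x|_*\le\rho+\delta\}\times[-1/4,-1/k]$. Then $N_k\to\infty$ and $t_k\to0$. By (\ref{31}), $|x_k|_*<\rho-\delta$ for large $k$. Let
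$$u^k(x,t)=N_k^{-1}v(x_k+x/N_k,\,t_k+t/N_k^2).$$
On the image of $\{|x|_*\le\rho\}\times[-1/8,t_k]$, we have $|u^k|\le1$. By (\ref{311}) and Lemma \ref{l21} b), the spatial derivatives of $u^k$ are bounded and equicontinuous there, uniformly in $k$. A subsequence converges with its spatial derivatives, locally uniformly in $\R^3\times]-\infty,0]$, to a bounded divergence free field $u$. It satisfies $(\curl u)_3=0$, $|u(0,0)|=1$, and
\begin{equation}\label{41}
\int\limits_{B(r)}|u(x,t)|^2dx\le Mr\qquad\mbox{for}\quad r^2>-t.
\end{equation}

Fix $t_*<0$ with $u(0,t_*)\ne0$. There is a point $x_*=(y_*,x_{*3})$ at which both $u_3(\cdot,t_*)$ and $\curl u(\cdot,t_*)$ are non-zero. Indeed, otherwise $u(\cdot,t_*)$ is harmonic on the open set where $u_3\ne0$. Then $u_3\Delta u_3=0$ everywhere, $u_3^2$ is subharmonic, and $u_3=0$ by (\ref{41}). On each horizontal plane, $(u_1,u_2)$ is then bounded and has zero curl and divergence, so it is constant. By (\ref{41}) again, $u(\cdot,t_*)=0$, which is false.

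Consequently, there are $\kappa,d\in]0,1[$ such that, for large $k$,
\begin{equation}\label{42}
|u^k_3(y_*,\zeta)|\ge2\kappa,\qquad|\curl u^k(y_*,\zeta)|\ge2\kappa
\end{equation}
for all $\zeta\in\Pi_*=]x_{*3}-d,x_{*3}+d[\times]t_*-d,t_*[$.

From now on, $\Omega$, $\widetilde\Omega$, $g$, $h$, $\psi$, and $\Xi$ refer to the scaled variables. Thus $g$, $h$, $\psi$ are divided by $N_k$, and $\Xi$ by $N_k^2$. Inequality (\ref{37}) holds with $u^k$ in place of $v$ and with the image $\mu^k$ of $\mu$ under the change of variables; no factor appears in front of the measure. The preimage of $\Pi_*$ lies in $]-\rho,\rho[\times]t,0[$ for any fixed $t<0$ and large $k$. So it is enough to show that
\begin{equation}\label{43}
\mu^k(\Pi_*)\ge c_*
\end{equation}
for large $k$. All constants below are positive and independent of $k$.

\emph{Step 2: a lower bound for $\psi$.} We normalize $h$ at $y_*$ as in Lemma \ref{l31} c). By (\ref{42}) and Lemma \ref{l31} b),
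\begin{equation}\label{44}
h(y,\zeta)\ne0\qquad\mbox{if}\quad|u^k(y,\zeta)|\le\kappa,\quad\zeta\in\Pi_*.
\end{equation}
Let $\mathcal A$ be the image of the annulus $\{\rho-\delta\le|y|<\rho+\delta\}$. By (\ref{31}), $|u^k|\le\kappa$ on the connected set $\mathcal A\times\Pi_*$ for large $k$. Changing the sign of $h$ if necessary, we may assume that $h<0$ there.

By (\ref{42}) and the bounds for the derivatives, $\na'g\ne0$ in a disc of a fixed radius around $y_*$, and $h=\pm(g-g(y_*,\zeta))$ in this disc. It follows that $h_+\ge c_1$ in $\Pi_*$. In particular, the maximum points of $h(\cdot,\zeta)$ in $\Omega$ do not belong to $\mathcal A$. Their distance to $\pa\Omega$ is at least $\delta N_k$.

Fix $L$ so that $c(M)/L\le\kappa$, with $c(M)$ from Lemma \ref{l21} c). By that lemma and (\ref{311}), for large $k$, every $\zeta\in\Pi_*$, and every $y\in\Omega$, there is a circle with center $y$ and radius in $]2L/3,3L/4[$ on which $|u^k(\cdot,\zeta)|\le\kappa$. These circles lie in $\widetilde\Omega$. Two of them intersect if their centers are at distance $L/2$. Moving the center towards $\pa\Omega$ in such steps, we join any one of the circles to $\mathcal A$. By (\ref{44}), $h<0$ on all of them, and hence $\psi\ge c_1$ there. Since $\psi\ge0$ in $\Omega$ and $|\na'\psi|=|\curl u^k|$ is bounded,
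\begin{equation}\label{45}
\int\limits_{|y-\bar y|<L}\psi(y,\zeta)\,dy\ge c_2
\end{equation}
for all $\zeta\in\Pi_*$ and all $\bar y\in\Omega$ with $\operatorname{dist}(\bar y,\pa\Omega)>L$.

\emph{Step 3: a lower bound for $\mu^k$.} On each plane, $\psi$ vanishes somewhere. In view of (\ref{45}), this requires a definite amount of the measure in (\ref{37}). To see it, consider, for $n=1,2$, $\xi\in\R^n$, and $0<s\le1$, the functions
$$\Gamma_n(\xi,s)=s^{-\frac n2}\exp\Big(-(1+\sqrt s)\frac{|\xi|^2}{4s}-3\sqrt s\Big).$$
Direct calculation gives
$$\frac{(\pa_s-\Delta)\Gamma_n}{\Gamma_n}=\frac{n-3}{2\sqrt s}-\Big(\frac32+\sqrt s\Big)\frac{|\xi|^2}{4s^{3/2}},\qquad
\frac{|\na\Gamma_n|}{\Gamma_n}\le(1+\sqrt s)\Big(\frac{|\xi|^2}{4s^{3/2}}+\frac1{4\sqrt s}\Big).$$
Hence $(\pa_s-\Delta)\Gamma_n+|\na\Gamma_n|\le0$. Let $\chi$ be a smooth convex function with $\chi(r)=0$ for $r\le1$ and $0<\chi(r)\le r$ for $r>1$. Then $\chi(\Lambda\Gamma_n)$ satisfies the same inequality for each $\Lambda>0$.

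We choose $s_0\in]0,d/2[$ so small that $\Gamma_1(0,s_0)>1$ and $\Gamma_1(\xi,s)<1$ for $|\xi|\ge d/2$, $s\le s_0$. We then choose $\Lambda$ so that $\Lambda\Gamma_2(\xi,s_0)\ge2$ for $|\xi|\le L$. Take any
$$\bar\zeta=(\bar x_3,\bar t)\in]x_{*3}-d/2,x_{*3}+d/2[\times]t_*-d/2,t_*[,$$
and let $\bar y$ be a maximum point of $h(\cdot,\bar\zeta)$ in $\Omega$. For $s=\bar t-t\in]0,s_0]$, put
$$\varphi=e^{-c_0s}\,\chi\big(\Lambda\Gamma_2(y-\bar y,s)\big)\,\chi\big(\Gamma_1(x_3-\bar x_3,s)\big),$$
where $c_0$ is a bound for $|\pa_1u^k_1+\pa_2u^k_2|$. The support of $\varphi$ has a fixed size, so it lies in the interior of $\Omega\times\Pi_*$ for large $k$. Moreover,
$$\pa_t\varphi+\Delta\varphi\ge c_0\varphi+|\na'\varphi|+|\pa_3\varphi|.$$
We test (\ref{37}) with $\varphi$ and use $\psi\ge0$, $|u^k|\le1$, and $|\Xi|\le\psi$. For $0<s<s_0$, we get
$$\int(\psi\varphi)(x,\bar t-s_0)\,dx\le\int(\psi\varphi)(x,\bar t-s)\,dx+\iint\limits_{0<\bar t-t\le s_0}\varphi\,dy\,d\mu^k.$$
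By (\ref{45}), the left hand side is at least $c_3$. The first term on the right tends to zero as $s\to0$, because $\psi$ is continuous, $\psi(\bar y,\bar\zeta)=0$, and $\varphi$ is dominated by a multiple of the heat kernel. Therefore
$$c_3\le4\pi\Lambda\int\limits_{\Pi_*\cap\{0<\bar t-t\le s_0\}}\Gamma_1(x_3-\bar x_3,\bar t-t)\,d\mu^k(x_3,t).$$
Integration in $\bar\zeta$ gives $c_3d^2/2\le c\Lambda s_0\,\mu^k(\Pi_*)$, which is (\ref{43}). Proposition \ref{p41} is proved.

\medskip
\textsc{Proof of Theorem \ref{t13}} By (\ref{310}), the measure $\mu$ is finite on $]-\rho,\rho[\times]-1/4,0[$. Hence $\mu(]-\rho,\rho[\times]t,0[)\to0$ as $t\to0$. By Proposition \ref{p41}, the origin cannot be singular. Theorem \ref{t13} is proved.

\medskip
\textsc{Proof of Corollary \ref{c14}} On compact subintervals of $]0,T_*[$, the strong solution is bounded and mild. By Lemma \ref{l51}, it is analytic in $\R^3\times]0,T_*[$.

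Suppose that $\omega_3\ge0$ for $t\in I$. Let $\eta\in C^\infty_0(\R^2)$ be non-negative and equal to one in the unit disc. For $t\in I$ and a.a. $x_3$, integration by parts gives
$$\int\limits_{\R^2}\omega_3\,\eta(y/r)\,dy\le c(\eta)\Big(\int\limits_{|y|>r}|v|^2dy\Big)^{\frac12}\to0\qquad\mbox{as}\quad r\to\infty.$$
So $\omega_3=0$ for $t\in I$. Under either assumption of the corollary, analyticity now implies that $\omega_3=0$ in $\R^3\times]0,T_*[$.

Assume that $T_*<+\infty$. By Theorem \ref{t13}, all points $(x,T_*)$ are regular. Since $v\in L_3$ and $p\in L_{3/2}$ in $\R^3\times]0,T_*[$, the $\varepsilon$-regularity theorem \cite[Lemma 2.2]{ESS} bounds $v$ for large $|x|$ and $T_*/2<t<T_*$. Thus $v$ is bounded in $\R^3\times]T_*/2,T_*[$ and can be continued as a strong solution beyond $T_*$. This contradiction proves Corollary \ref{c14}.

\medskip
\textsc{Proof of Theorem \ref{t15}} Suppose that the statement fails for some $M$ and $\tau$. Then there are solutions $v^k$, $p^k$ which are singular at $z=0$ and satisfy (\ref{12}) and (\ref{13}) with $\varepsilon=1/k$. By interpolation and the Calder\'on-Zygmund estimate, $v^k$ is bounded in $L_3$ and $p^k$ in $L_{3/2}$ over $\R^3\times]-1,0[$. By Lemma \ref{l21} d), a subsequence converges locally to a suitable weak solution $v$, $p$ with the same bounds, and $z=0$ is a singular point of $v$. By weak lower semicontinuity, either $\omega_3=0$ in $B\times]-1,-1+\tau[$ or $\omega_3\ge0$ in $\R^3\times]-1,-1+\tau[$.

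As $|v|^2+|v|^3+|p||v|$ is integrable, the spatial cut-off can be removed from the local energy inequality. So, for a.a. $t_1$, we have $v(\cdot,t_1)\in W^1_2(\R^3)$, and $v$ is a weak Leray-Hopf solution on $]t_1,0[$ with these data. Take such a $t_1<-1+\tau$. The strong solution starting at $t_1$ coincides with $v$ as long as both exist. By Corollary \ref{c14}, it is global. Hence $v$ is bounded near $t=0$, which is a contradiction. Theorem \ref{t15} is proved.

\medskip
\textsc{Proof of Corollary \ref{c16}} By scaling, we may assume that $\ell=1$ and $\|v_0\|_{L_2}\le M$. If $T_*$ is finite, then $\tau_0<T_*\le cM^4$, see \cite{Le}. As in the proof of Corollary \ref{c14}, there is a singular point $(x_0,T_*)$. The solution
$$\sqrt{T_*}\,v\big(x_0+\sqrt{T_*}\,x,\;T_*(1+t)\big)$$
is singular at $z=0$ and satisfies (\ref{12}) with the bound $2M^2/\sqrt{\tau_0}$. It also satisfies the second inequality in (\ref{13}) with $\tau=\tau_0/(cM^4)$ and $\varepsilon=\widehat\varepsilon/\sqrt{\tau_0}$. For sufficiently small $\widehat\varepsilon(M)$, this contradicts Theorem \ref{t15}. Corollary \ref{c16} is proved.

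\section{Appendix}

\textsc{Proof of Lemma \ref{l31}} We construct the real curve traced by the analytic continuation of the local relation between $g$ and $w$. The function $h$ will be a coordinate along this curve.

\emph{Step 1: the local relation.} Call a point $(y,\zeta)$ ordinary if $\na'g\ne0$ there. By (\ref{32}), near an ordinary point we have $w=\Psi(g,\zeta)$ with a unique analytic germ $\Psi(\lambda,\zeta)$. For a multi-index $\alpha$, put $f_\alpha=(\pa_\zeta^\alpha\Psi)(g,\zeta)$. Then
$$f_0=w,\qquad f_{\alpha+e_j}=\pa_{\zeta_j}f_\alpha-\pa_{\zeta_j}g\,\frac{\na'g\cdot\na'f_\alpha}{|\na'g|^2}.$$
So each $f_\alpha$ is a polynomial in the derivatives of $g$ and $w$, divided by a power of $|\na'g|^2$. In Steps 2 and 3, $\zeta$ is fixed and $g(\cdot,\zeta)$ is not constant.

\emph{Step 2: the curve.} By a sheet we mean a family $(\Psi_\alpha)$ of real analytic functions of $\lambda$ on an open interval which cannot be extended, as a family, to a larger open interval. Any family of analytic functions on an interval extends to a unique sheet. We regard different sheets as disjoint copies of their intervals. An ordinary point $y$ determines the sheet $S(y)$ extending $(\pa^\alpha_\zeta\Psi(\cdot,\zeta))$, and the point $\lambda=g(y)$ on it. The sheet $S(y)$ is locally constant in $y$. Two ordinary points give the same point of the same sheet if and only if they have the same value of $g$ and the same germ $\Psi$ in the variables $(\lambda,\zeta)$.

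A branch $\beta$ at $\lambda_0$ consists of a sign $e=\pm1$ and the germ of a family $(\Psi_\alpha)$ on the side $e(\lambda-\lambda_0)>0$ of $\lambda_0$. We call it admissible if, for some integer $k\ge1$, all the functions
\begin{equation}\label{51}
\tau\mapsto\Psi_\alpha(\lambda_0+e\tau^k),\qquad\tau>0,
\end{equation}
extend holomorphically to a common punctured disc $0<|\tau|<\tau_1$. Equivalently, as functions of $\log|\lambda-\lambda_0|$, they extend to a common left half-plane and have the period $2\pi ik$ there. The possible values of $k$ are therefore the multiples of the least one, which we call the order of $\beta$.

Let $k$ be the order. The extensions of (\ref{51}) have real Laurent coefficients. Their values for $\tau<0$ define a branch $\beta^*$ at $\lambda_0$, with the sign $(-1)^ke$. In the logarithmic variable, this operation is the shift by $\pi ik$. Hence $\beta^*$ is admissible of order $k$, and $\beta^{**}=\beta$. Also, $\beta^*\ne\beta$: for odd $k$ the signs differ, and for even $k$ equality would allow us to replace $k$ by $k/2$.

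If $\lambda_0$ is an interior point of the sheet containing $\beta$, then $k=1$ and $\beta^*$ is the branch of the same sheet on the other side of $\lambda_0$. It follows that $\beta\mapsto\beta^*$ arranges the admissible ends of sheets in pairs. We join the two ends in each pair by adding one point, and denote the resulting space by $\mathcal K$. The function $\lambda$ is continuous on $\mathcal K$.

A sheet has two ends, and each is joined to at most one other end. So every component of $\mathcal K$ is a chain or a finite cycle of sheets, and has exactly two orientations. Having chosen one, we put $\sigma(S)=1$ if $\lambda$ increases along $S$, and $\sigma(S)=-1$ otherwise. Then $\int\sigma\,d\lambda$ is an injective coordinate on the component. For a cycle, it is understood modulo the total length.

\emph{Step 3: definition of $h$.} Let $y(s)$ be a segment in $\widetilde\Omega$ on which $\gamma(s)=g(y(s))$ is not constant. All but finitely many of its points are ordinary. Near any $s_0$, there is an analytic coordinate $\xi=\xi(s)$ with $\xi(s_0)=0$ and
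\begin{equation}\label{52}
\gamma=\lambda_0+e\xi^N,\qquad e=\pm1,\quad N\ge1.
\end{equation}
By Step 1, the functions $f_\alpha(y(s))$ extend holomorphically to a common punctured disc in $\xi$. Indeed, their numerators extend wherever $g$ and $w$ do, and the zeros of the extension of $|\na'g(y(s))|^2$ are isolated. Thus the points with $\xi>0$ define an admissible branch $\beta$, whose order $k$ divides $N$. Substituting $\tau=\xi^{N/k}$ in (\ref{51}), we see that the points with $\xi<0$ define $\beta$ if $N/k$ is even, and $\beta^*$ if it is odd.

In either case, $s\mapsto(S(y(s)),\gamma(s))$ extends to a continuous path in $\mathcal K$. Its position at $s_0$ determines $g(y(s_0))=\lambda_0$. It determines $w(y(s_0))$ as well, since this number is the value at $\tau=0$ of the function (\ref{51}) with $\alpha=0$, and that value is the same for $\beta$ and $\beta^*$.

Any two points $y_1,y_2\in\widetilde\Omega$ can be joined by two such segments, meeting at an ordinary point where $g$ differs from $g(y_1)$ and $g(y_2)$. Hence all sheets $S(y)$ lie in one component of $\mathcal K$. We orient it and put $\sigma(y)=\sigma(S(y))$ at ordinary points. This sign is locally constant, so the field $\sigma\na'g$, extended by zero, is locally Lipschitz. Its curl vanishes at ordinary points, that is, almost everywhere. Therefore
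$$\sigma\na'g=\na'h$$
for a function $h\in C^1(\widetilde\Omega)$, determined up to its sign and an additive constant. This gives a).

Along the above segments, $dh=\sigma\,d\lambda$. So, if $h(y_1)=h(y_2)$, the corresponding path in $\mathcal K$ begins and ends at the same point. This gives b). It also shows that ordinary points defining different points of $\mathcal K$ have different values of $h$.

\emph{Step 4: dependence on $\zeta$.} Let $\sigma(y_*,\zeta)=1$ for $\zeta\in\Pi_*$. We show that, if $(y,\zeta_0)$ is ordinary and $\zeta_0\in\Pi_*$, then $\sigma(y,\zeta)$ is constant for $\zeta$ near $\zeta_0$. It then follows that $\sigma\na'g$ is continuous in $(y,\zeta)$, and c) is obtained by integration.

Join $y_*$ to $y$ by two segments as in Step 3, for $\zeta=\zeta_0$. Compact pieces consisting of ordinary points remain ordinary for $\zeta$ near $\zeta_0$, and $\sigma(\cdot,\zeta)$ is constant on each of them. So it suffices to consider a small interval $[s_-,s_+]$ around a non-ordinary point $s_0$, and to show that the product $\sigma_-\sigma_+$ of the signs at its ends does not depend on $\zeta$.

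We choose the interval so that $\xi(s_-)=-\xi(s_+)$ in (\ref{52}), and put $\lambda_\pm=\gamma(s_\pm,\zeta_0)$. Since $\pa_s\gamma(s_\pm,\zeta_0)\ne0$, we can move the ends continuously with $\zeta$ so that $\gamma(s_\pm(\zeta),\zeta)=\lambda_\pm$. For $\zeta$ near $\zeta_0$, the function $\gamma(\cdot,\zeta)$ takes neither of the values $\lambda_\pm$ inside the interval. Let $\Psi^\pm$ be the functions of Step 1 at the two ends.

If $\lambda_-=\lambda_+$ and $\Psi^-=\Psi^+$ near $(\lambda_+,\zeta_0)$, then the ends lie on the same sheet for all $\zeta$ near $\zeta_0$, and $\sigma_-\sigma_+=1$.

Otherwise, by the identity theorem in the variables $(\lambda,\zeta)$, the ends define different points of $\mathcal K$ for every $\zeta$ near $\zeta_0$. The values of $h$ at the ends are then different. Neither is taken inside the interval, because $g$ is a function of $h$. Thus $h$ stays strictly between these two values, and the non-zero derivatives $\pa_sh=\sigma\pa_s\gamma$ at the two ends have the same sign. So
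$$\sigma_-\sigma_+=\operatorname{sign}\big(\pa_s\gamma(s_-(\zeta),\zeta)\,\pa_s\gamma(s_+(\zeta),\zeta)\big),$$
which is constant near $\zeta_0$. Lemma \ref{l31} is proved.

\medskip
The last statement is well known. For completeness, we recall its proof by the method of parameters, cf. \cite{An}.

\begin{lemma}\label{l51}
A bounded mild solution to the NSE's in $\R^3\times]t_1,t_2[$ is real analytic in $(x,t)$.
\end{lemma}

\textsc{Proof} Fix $t_0\in]t_1,t_2[$. For $\lambda>0$ and $\xi\in\R^3$, the function $V(x,s)=v(x+s\xi,t_0+\lambda s)$ is, for small $s$, the unique bounded solution of
$$V(s)=e^{s\mathcal L}v(t_0)-\lambda\int\limits_0^se^{(s-s')\mathcal L}\,\mathbb P\dv(V\otimes V)(s')\,ds',\qquad\mathcal L=\lambda\Delta+\xi\cdot\na.$$
Now let the parameters be complex, with $|\lambda-1|<1/4$ and $|\xi|<1$. For $s\le1$, the Gaussian kernel of $e^{s(\mathcal L-\Delta/2)}$ is bounded in $L_1$ and holomorphic in $(\lambda,\xi)$. The norm of $e^{s\Delta/2}\mathbb P\dv$ in $L_\infty$ is at most $c/\sqrt s$. Hence the Picard iterations are holomorphic in $(\lambda,\xi)$ and converge uniformly for $s\le s_0$, where $s_0$ depends only on $\sup|v|$. For fixed $x$ and $s>0$, the map $(\xi,\lambda)\mapsto(x+s\xi,t_0+\lambda s)$ is an affine isomorphism. So $v$ is analytic near $(x,t_0+s)$ for $0<s\le s_0$, $t_0+s<t_2$. Since $t_0$ is arbitrary, Lemma \ref{l51} is proved.

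\begin{thebibliography}{99}

\bibitem{AB} Albritton, D., Barker, T., On local Type I singularities of the Navier-Stokes equations and Liouville theorems, J. Math. Fluid Mech. 21 (2019); arXiv:1811.00502.

\bibitem{An} Angenent, S., Nonlinear analytic semiflows, Proc. Roy. Soc. Edinburgh Sect. A 115 (1990), 91--107.

\bibitem{BM} Bierstone, E., Milman, P., Semianalytic and subanalytic sets, Publ. Math. IH\'ES 67 (1988), 5--42.

\bibitem{CKN} Caffarelli, L., Kohn, R., Nirenberg, L., Partial regularity of suitable weak solutions of the Navier-Stokes equations, Comm. Pure Appl. Math. 35 (1982), 771--831.

\bibitem{CC} Chae, D., Choe, H.-J., Regularity of solutions to the Navier-Stokes equation, Electron. J. Differential Equations 1999, No. 05, 1--7.

\bibitem{ESS} Escauriaza, L., Seregin, G., \v Sver\'ak, V., $L_{3,\infty}$-solutions of the Navier-Stokes equations and backward uniqueness, Russian Math. Surveys 58 (2003), 211--250.

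\bibitem{GS} Gallay, Th., \v Sver\'ak, V., Remarks on the Cauchy problem for the axisymmetric Navier-Stokes equations, Confluentes Math. 7 (2015), 67--92.

\bibitem{Ka} Kaiser, R., A toroidal magnetic field theorem, Comm. Math. Phys. 290 (2009), 633--649.

\bibitem{KSB} Kaiser, R., Schmitt, B. J., Busse, F. H., On the invisible dynamo, Geophys. Astrophys. Fluid Dynam. 77 (1994), 93--109.

\bibitem{KRZ} Kukavica, I., Rusin, W., Ziane, M., An anisotropic partial regularity criterion for the Navier-Stokes equations, J. Math. Fluid Mech. 19 (2017), 123--133.

\bibitem{La} Ladyzhenskaya, O. A., On unique solvability in the large of the three-dimensional Cauchy problem for the Navier-Stokes equations with axial symmetry, Zap. Nauchn. Sem. LOMI 7 (1968), 155--177.

\bibitem{LS} Ladyzhenskaya, O. A., Seregin, G. A., On partial regularity of suitable weak solutions to the three-dimensional Navier-Stokes equations, J. Math. Fluid Mech. 1 (1999), 356--387.

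\bibitem{LR} Lei, Z., Ren, X., Quantitative partial regularity of the Navier-Stokes equations and applications, arXiv:2210.01783.

\bibitem{LRT} Lei, Z., Ren, X., Tian, G., A geometric characterization of potential Navier-Stokes singularities, arXiv:2501.08976.

\bibitem{Le} Leray, J., Sur le mouvement d'un liquide visqueux emplissant l'espace, Acta Math. 63 (1934), 193--248.

\bibitem{Li} Lin, F.-H., A new proof of the Caffarelli-Kohn-Nirenberg theorem, Comm. Pure Appl. Math. 51 (1998), 241--257.

\bibitem{NP1} Neustupa, J., Penel, P., Regularity of a suitable weak solution to the Navier-Stokes equations as a consequence of regularity of one velocity component, in: Applied Nonlinear Analysis, Kluwer/Plenum, New York, 1999, 391--402.

\bibitem{NP2} Neustupa, J., Penel, P., Regularity of a weak solution to the Navier-Stokes equations via one component of a spectral projection of vorticity, arXiv:1207.3692.

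\bibitem{RS} Rusin, W., \v Sver\'ak, V., Minimal initial data for potential Navier-Stokes singularities, J. Funct. Anal. 260 (2011), 879--891.

\bibitem{S} Seregin, G., Regularity for suitable weak solutions to the Navier-Stokes equations in critical Morrey spaces, arXiv preprint, July 2006.

\bibitem{SZ} Seregin, G., Zhou, D., Regularity of solutions to the Navier-Stokes equations in $\dot B^{-1}_{\infty,\infty}$, arXiv:1802.03600.

\bibitem{UY} Ukhovskii, M. R., Yudovich, V. I., Axially symmetric flows of ideal and viscous fluids filling the whole space, J. Appl. Math. Mech. 32 (1968), 52--61.

\end{thebibliography}

\end{document}
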